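# The PPT Distillable Entanglement of Isotropic States and the Two-Way Capacity of the Depolarizing Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** The relative entropy of entanglement is the standard upper bound on the rate at which entanglement can be distilled from isotropic states. It is therefore also the standard upper bound on the two-way quantum capacity of the depolarizing channel. Rains introduced a relaxation of the distillation problem, by PPT operations, and obtained upper and lower bounds for isotropic states that differ at first order in the noise. In this work the PPT distillable entanglement of every isotropic state is determined, together with the exact strong converse exponent. The answer is given by a single obstacle problem in the complex plane. It is strictly smaller than the relative entropy bound for every mixed entangled isotropic state, and at noise level $\varepsilon\to0$ the difference has exact order $\varepsilon^3\log^2(1/\varepsilon)$. Consequently, no adaptive protocol attains the relative entropy bound for the depolarizing channel. For entangled Bell diagonal states of two qubits, PPT operations attain the bound if and only if the rank is at most three.

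## 1. Introduction

Bennett et al. showed that two parties who share many noisy entangled pairs can convert them into fewer, nearly perfect pairs by local operations and classical communication (LOCC) [2, 3]. The best conversion rate is the *distillable entanglement*, denoted $D_\leftrightarrow$. Their main example was a maximally entangled pair subjected to depolarizing noise. Its distillable entanglement is still unknown. This work settles whether the standard upper bound for this example is attained, and it solves the standard relaxation of the problem.

### 1.1 The Model

Let $\Phi$ be the projector onto $d^{-1/2}\sum_i|ii\rangle\in\mathbb C^d\otimes\mathbb C^d$, where $d\ge2$. The *isotropic state* with noise $\varepsilon\in(0,1)$ is
$$\rho=(1-\varepsilon)\tau_0+\varepsilon\tau_1,\qquad \tau_0=\Phi,\quad \tau_1=\frac{I-\Phi}{d^2-1}.\tag{1}$$
It is entangled exactly when $\varepsilon<1-1/d$. Throughout, logarithms are natural, $r=\varepsilon/(1-\varepsilon)$, and $h(\varepsilon)=\log(1+r)-\varepsilon\log r$ is the binary entropy.

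The state (1) is the Choi state of a depolarizing channel. Depolarizing and Pauli channels can be simulated by teleportation over their Choi states. Hence any protocol with $n$ channel uses and unlimited two-way classical communication reduces to an LOCC operation on $\rho^{\otimes n}$, and the two-way quantum capacity is $Q_\leftrightarrow=D_\leftrightarrow(\rho)$ [3, 8].

### 1.2 Adaptive Protocols

For $d=2$ the hashing protocol measures parity checks that are chosen in advance, and it attains the rate $\log2-h(\varepsilon)-\varepsilon\log3$ [3]. Protocols that choose later checks from the outcomes of earlier ones do strictly better [6, 7, 15]. All protocols are subject to the relative entropy bound [9, 14]
$$D_\leftrightarrow(\rho)\le E:=\log d-h(\varepsilon)-\varepsilon\log(d-1),\qquad 0<\varepsilon<1-1/d.\tag{2}$$
The corresponding bound is attained for dephasing, erasure and pure loss channels. The depolarizing case was left open in [8].

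### 1.3 PPT Operations

Let $\Gamma$ denote the partial transpose. A channel is a *PPT operation* if it remains completely positive after conjugation by $\Gamma$. Every LOCC operation is PPT, so the PPT distillable entanglement $D_\Gamma$ is at least $D_\leftrightarrow$. Rains [9, 10] proved that
$$E-\varepsilon\log\frac{d+1}{d-1}\le D_\Gamma(\rho)\le E.\tag{3}$$
For isotropic states $E$ is also the regularized Rains bound. Regula, Fang, Wang and Gu [12] showed that this bound is attained by a larger class of operations, leaving open whether PPT operations attain it.

Section 3 determines $D_\Gamma(\rho)$. Section 4 shows that it is strictly less than $E$ and finds the order of the difference at low noise. Section 5 treats Pauli channels and Werner states. Proofs are collected in Section 7.

The author recalls, but has not been able to verify, a recent preprint of L. Lami that separates $D_\Gamma$ from the regularized Rains bound for some Werner states of large dimension. No priority is claimed for the existence of such a separation. To the author's knowledge the exact rate is new, as is any improvement of (2) for the qubit depolarizing channel.

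## 2. Tests and Polynomials

In this section $\tau_0\neq\tau_1$ are arbitrary bipartite states and $\rho=(1-\varepsilon)\tau_0+\varepsilon\tau_1$.

### 2.1 Fidelity

For $R\ge0$, let $F_n(R)$ be the largest fidelity with a maximally entangled state of Schmidt rank $K=\lceil e^{nR}\rceil$ that a PPT operation can obtain from $\rho^{\otimes n}$. Then $D_\Gamma(\rho)$ is the supremum of the rates $R$ for which $F_n(R)\to1$. Rains [10] proved that
$$F_n(R)=\max\{\operatorname{tr}M\rho^{\otimes n}:\ 0\le M\le I,\ \|M^\Gamma\|_\infty\le1/K\}.\tag{4}$$

For a feasible $M$ and $z\in\mathbb C$, define
$$f(z)=\operatorname{tr}M(\tau_0+z\tau_1)^{\otimes n},\qquad N(z)=\|(\tau_0+z\tau_1)^\Gamma\|_1 .$$
The fidelity attained by $M$ is $f(r)/(1+r)^n$. The coefficient of $z^w$ in $f$ lies between $0$ and $\binom nw$. Since $\operatorname{tr}XY=\operatorname{tr}X^\Gamma Y^\Gamma$, it follows that
$$|f(z)|\le f(|z|)\le(1+|z|)^n\quad\text{and}\quad|f(z)|\le e^{-nR}N(z)^n.\tag{5}$$

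### 2.2 The Obstacle Problem

For $R\in\mathbb R$, define the continuous function
$$\Psi_R(z)=\min\{\log(1+|z|),\ \log N(z)-R,\ \log N(|z|)-R\}.$$
It is bounded below, because linear independence of $\tau_0$ and $\tau_1$ gives $N(z)\ge c(1+|z|)$. Let $V_R$ be the largest subharmonic function on $\mathbb C$ with $V_R\le\Psi_R$. It exists because the upper regularization of the supremum of all subharmonic minorants is again a subharmonic minorant. Such envelopes are standard in potential theory with an external field [13]. Put
$$\Delta(R)=\log(1+r)-V_R(r),\qquad R^*=\max\{R:\Delta(R)=0\}.\tag{6}$$

The function $\Delta$ is nonnegative, nondecreasing and 1-Lipschitz, and it is positive for large $R$. The minorant $\log|1+z|$ shows that $\Delta(0)=0$. Thus $R^*$ is well defined and nonnegative.

By (5), $n^{-1}\log|f|$ is a subharmonic minorant of $\Psi_R$ unless $f=0$. Therefore, for every $n$,
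$$F_n(R)\le e^{-n\Delta(R)},\qquad\text{and hence}\qquad D_\Gamma(\rho)\le R^*.\tag{7}$$

## 3. The Optimal Rate

For isotropic states, $\Phi^\Gamma$ is the swap operator divided by $d$. Evaluating on the symmetric and antisymmetric subspaces gives
$$N(z)=\tfrac12\big(|z+d+1|+|z-d+1|\big).\tag{8}$$
The following theorem shows that (7) is then exact.

**Theorem 3.1.** *For every $d\ge2$ and $\varepsilon\in(0,1)$, the isotropic state satisfies*
$$D_\Gamma(\rho)=R^*\qquad\text{and}\qquad\lim_{n\to\infty}-\frac1n\log F_n(R)=\Delta(R)\quad\text{for all }R\ge0,$$
*where $\Delta$ and $R^*$ are given by (6) and (8).*

The formula involves no limit over the number of copies. Moreover, $V_R$ does not depend on $\varepsilon$, so one obstacle problem identifies all noise levels at which the rate $R$ is achievable. They are the levels for which $V_R$ touches $\log(1+|z|)$ at $z=\varepsilon/(1-\varepsilon)$. At every rate above $R^*$ the fidelity decays exponentially.

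## 4. Comparison with the Relative Entropy Bound

**Theorem 4.1.** *Fix $d\ge2$. For every $0<\varepsilon<1-1/d$, the isotropic state satisfies $D_\Gamma(\rho)<E$. There are constants $c_d,C_d>0$ such that, for all sufficiently small $\varepsilon$,*
$$c_d\,\varepsilon^3\log^2(1/\varepsilon)\le E-D_\Gamma(\rho)\le C_d\,\varepsilon^3\log^2(1/\varepsilon).$$

Thus neither bound in (3) is the true rate at low noise, although the upper one is correct through second order.

The source of the gap is geometric. By (5) and (8), the bound $|f|\le(de^{-R})^n$ holds on the disc $|z|\le d-1$ and also on the segment $[-d-1,-d+1]$. The disc, together with the first part of (5), yields (2). The segment meets the disc at right angles, and the two corners so formed prevent $f$ from growing as equality in (2) would require.

The reduction in Section 1.1 and inequality (7) give the following.

**Corollary 4.2.** *For the depolarizing channel with $0<\varepsilon<1-1/d$,*
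$$Q_\leftrightarrow=D_\leftrightarrow(\rho)\le R^*<E.$$
*Every two-way assisted protocol with $n$ channel uses and rate $R>R^*$ has entanglement fidelity at most $e^{-n\Delta(R)}$, where $\Delta(R)>0$.*

## 5. Illustrative Examples

*Pauli channels.* Let $\Phi_0,\dots,\Phi_3$ be the Bell projectors on two qubits. Up to local unitaries, every mixed entangled Bell diagonal state has the form
$$\rho=(1-\varepsilon)\Phi_0+\varepsilon(q_1\Phi_1+q_2\Phi_2+q_3\Phi_3),\qquad 0<\varepsilon<1/2,$$
where $q_1\ge q_2\ge q_3\ge0$ and $\sum q_i=1$. These states are Choi states of Pauli channels. Their relative entropy of entanglement is $\log2-h(\varepsilon)$ for every choice of $q$ [14].

**Theorem 5.1.** *If $q_3=0$, then $D_\Gamma(\rho)=\log2-h(\varepsilon)$. If $q_3>0$, then $D_\Gamma(\rho)<\log2-h(\varepsilon)$, and the same strict inequality holds for the two-way quantum capacity of the Pauli channel.*

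*Werner states.* Let $\tau_0$ and $\tau_1$ be the normalized projectors onto the antisymmetric and symmetric subspaces of $\mathbb C^d\otimes\mathbb C^d$. The conditions used to prove Theorem 3.1 hold for this pair. Its conclusions therefore also hold for Werner states, with
$$N(z)=\big(|z-1|+|d+1+(d-1)z|\big)/d.$$

## 6. Discussion

In this work Rains' semidefinite program was reduced, for isotropic states, to an extremal problem for polynomials with nonnegative coefficients. The limit of that problem gives the PPT distillable entanglement exactly. It also shows that the relative entropy bound is not the two-way quantum capacity of the depolarizing channel.

The exact value of $Q_\leftrightarrow$ is not determined here. The operations constructed below are PPT and need not be LOCC, so $Q_\leftrightarrow$ may be well below $R^*$. The results also give no bound on the secret key capacity, since (4) concerns maximally entangled targets only.

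## 7. Technical Details

Standard facts about subharmonic functions are taken from [5, 11]. The letters $c$ and $C$ denote positive constants that may change from line to line.

### 7.1 Technical Conditions

**Condition 1.** The states $\tau_0,\tau_1$ are distinct and their partial transposes commute. Then $N(z)=\sum_i|\alpha_i+\beta_iz|$ with $\alpha_i,\beta_i$ real.

**Condition 2.** $\tau_i=P_i/\operatorname{tr}P_i$ for complementary projectors $P_0,P_1$. Both $P_i^\Gamma$ lie in the span of two complementary projectors $S_0,S_1$. The state $\tau_1$ is separable.

**Condition 3.** There are numbers $r<s<s'$ such that $N=d$ on $[-s',s]$.

Condition 2 implies Condition 1, and it holds for isotropic and Werner states. Entangled isotropic states satisfy Condition 3 with $s=d-1$ and $s'=d+1$.

Let $\mathcal P$ be the class of subharmonic functions $u\not\equiv-\infty$ on $\mathbb C$ such that $u(\bar z)=u(z)\le u(|z|)$. For $u\in\mathcal P$ and $a>0$, the value $u(a)$ is the maximum of $u$ on $|z|=a$. It is therefore a finite, nondecreasing, convex function of $\log a$.

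### 7.2 Proof of Theorem 3.1

This proof requires Condition 2. The first lemma is an instance of the classical polarization argument [1].

**Lemma 7.1.** *Let $\Psi:\mathbb C\to\mathbb R$ be continuous, and suppose that on each circle $|z|=a$ it is a nondecreasing function of $\operatorname{Re}z$. If $\Psi$ has a subharmonic minorant, then its largest one, $V$, belongs to $\mathcal P$. Under Condition 1, the function $\min\{N(z),N(|z|)\}$ has this monotonicity, so $V_R\in\mathcal P$.*

*Proof.* Maximality gives $V(\bar z)=V(z)$. Fix $z_0\notin[0,\infty)$. Let $\sigma$ be the reflection, in a line through $0$, that exchanges $z_0$ and $|z_0|$. Let $\Omega$ be the open half-plane bounded by this line that contains $1$. For $z\in\Omega$ we have $|z-1|\le|\sigma z-1|$, so $\Psi(\sigma z)\le\Psi(z)$.

Set $V'=\max(V,V\circ\sigma)$ on $\Omega$ and $V'=V$ elsewhere. This function is upper semicontinuous. It satisfies the submean inequality on the line, because $V'\ge V$ with equality there. Hence $V'$ is a subharmonic minorant of $\Psi$, and $V'=V$. This gives $V(z_0)\le V(|z_0|)$.

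For the last claim, each $|\alpha_i+\beta_iae^{i\theta}|$ is concave in $\cos\theta$. If $g$ is concave on $[-1,1]$, then $\min\{g,g(1)\}$ is nondecreasing. $\square$

The next lemma rests on Theorem 1 of Bergweiler and Eremenko [4]. It states that a measure $\mu$ on $\mathbb C$ is a weak limit of normalized zero counting measures of polynomials with positive coefficients if and only if $\mu$ is invariant under conjugation, $\mu(\mathbb C)\le1$, and
$$U(z)=\int_{|\zeta|\le1}\log|z-\zeta|\,d\mu(\zeta)+\int_{|\zeta|>1}\log|1-z/\zeta|\,d\mu(\zeta)$$
satisfies $U(z)\le U(|z|)$.

**Lemma 7.2.** *Let $u\in\mathcal P$ and $u\le\Psi$, where $\Psi(z)-\frac12\log(1+|z|^2)$ extends to a continuous real function on the Riemann sphere. There are polynomials $p_j$ with positive coefficients, of degrees $k_j\ge1$, such that $u_j=k_j^{-1}\log|p_j|$ has the following properties: $u_j\le\Psi+o(1)$ uniformly on $\mathbb C$, and $u_j\to u$ locally uniformly on $(0,\infty)$.*

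*Proof.* Since $u\le\log^+|z|+C$, its Riesz measure $\mu$ has mass at most one and $u-U$ is constant. Take $p_j$ from the cited theorem. On the sphere, their zero measures $\mu_j$ converge weakly to $\hat\mu=\mu+(1-\mu(\mathbb C))\delta_\infty$. Let $\chi$ be the chordal distance. After multiplying each $p_j$ by a positive constant, there is one constant $c_0$ such that
$$u_j-\tfrac12\log(1+|z|^2)=c_0+\int\log\chi(z,\cdot)\,d\mu_j,\qquad u-\tfrac12\log(1+|z|^2)=c_0+\int\log\chi(z,\cdot)\,d\hat\mu .$$

The kernel $\log\chi$ is a decreasing limit of continuous kernels. So, whenever $z_j\to z$ on the sphere, the upper limit of the first integral at $z_j$ is at most the second integral at $z$. By compactness, $u_j\le\Psi+o(1)$ uniformly. Also $\limsup u_j(a)\le u(a)$ for $a>0$.

The map $\zeta\mapsto\log\chi(\cdot,\zeta)$ is continuous into $L^1$ of the sphere, so $u_j\to u$ in $L^1_{\rm loc}$. Since $u_j\le u_j(a)$ on $|z|<a$, the bound $u\le\liminf u_j(a)$ holds almost everywhere on that disc, and hence everywhere on it. Continuity of $u$ on $(0,\infty)$ gives $u_j(a)\to u(a)$. The convergence is locally uniform because the functions are monotone there. $\square$

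The third lemma converts polynomials into operators. It uses the elementary bound
$$\inf_{a>0}(1+a)^na^{-w}\le(n+1)\binom nw,\qquad0\le w\le n.\tag{9}$$

**Lemma 7.3.** *Let $f(z)=\sum_wm(w)\binom nwz^w$ with $0\le m\le1$, and suppose that $|f|\le AN^n$ on $\mathbb C$. There is an operator $0\le M\le I$ with $\operatorname{tr}M(\tau_0+z\tau_1)^{\otimes n}=f(z)$ and $\|M^\Gamma\|_\infty\le(n+1)A$.*

*Proof.* Take $M=\sum_{e\in\{0,1\}^n}m(|e|)P_{e_1}\otimes\cdots\otimes P_{e_n}$. By permutation symmetry, $M^\Gamma=\sum_e\lambda(|e|)S_{e_1}\otimes\cdots\otimes S_{e_n}$ for some real numbers $\lambda(j)$. Write
$$(\tau_0+z\tau_1)^\Gamma=\alpha(z)\frac{S_0}{\operatorname{tr}S_0}+\beta(z)\frac{S_1}{\operatorname{tr}S_1}.$$
Then $N=|\alpha|+|\beta|$ and $f=\sum_j\lambda(j)\binom nj\alpha^{n-j}\beta^j$. The ratio $\beta/\alpha$ is a nonconstant Möbius map, so
$$\Big|\sum_j\lambda(j)\binom nj\xi^j\Big|\le A(1+|\xi|)^n\quad\text{for all }\xi\in\mathbb C .$$
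Cauchy's estimate and (9) give $|\lambda(j)|\le(n+1)A$. $\square$

The exponent in the theorem now follows. Apply Lemma 7.2 to $V_R\le\Psi_R$. Given $\eta>0$, this yields a polynomial $p$ of degree $k$, with positive coefficients, such that $|p|\le e^{k(\Psi_R+\eta)}$ and $p(r)\ge e^{k(V_R(r)-\eta)}$. Keep $n'=k\lfloor n/k\rfloor$ of the $n$ copies and use
$$f=\frac{e^{-kR-n'\eta}}{2(n'+1)}\,p^{n'/k}.$$
By (9), this polynomial has $0\le m\le1$. Lemma 7.3 gives an operator that is feasible in (4), so $F_n(R)\ge e^{-n(\Delta(R)+2\eta)-o(n)}$. Together with (7), this proves the stated limit.

A zero exponent does not by itself imply that the fidelity tends to one. The last lemma supplies this step.

**Lemma 7.4.** *Suppose that $u\in\mathcal P$ satisfies $u\le\log N-R$, $u(r)=\log(1+r)$, and $u(a)\le\log(1+a)$ for $0<a\le r$. Then $D_\Gamma(\rho)\ge R$.*

*Proof. Step 1: a polynomial with exact contact.* Fix a rational $\varepsilon'\in(\varepsilon,1)$ and let $u_0(z)=\log(1+r)+\varepsilon'\log(|z|/r)$. Then $u_0-\log N$ is bounded above. For a small rational $\gamma>0$, put
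$$G(a)=(1-\gamma)u(a)+\gamma u_0(a)-\log(1+a).$$
Then $G\le0$ on $(0,r]$ and $G(r)=0$. As a function of $\log a$, $u$ is convex with left derivative at least $\varepsilon$ at $r$. Hence the right derivative of $G$ there is at least $\gamma(\varepsilon'-\varepsilon)$, and $G$ takes positive values.

Take $u_j$ from Lemma 7.2 with $\Psi=\log N-R$, and define $G_j$ by replacing $u$ with $u_j$. Then $G_j\to G$ locally uniformly. For large $j$,
$$G_j(a)\le C+\gamma(\varepsilon'\log a-\log(1+a)),$$
and the right side tends to $-\infty$ at $0$ and at $\infty$. So, for some fixed large $j$, $G_j$ has a positive global maximum at a point $r_1>r$.

Choose an integer $k\ge1$ such that $k\gamma\varepsilon'$ and $k(1-\gamma)/k_j$ are integers. Let $p$ be the positive multiple of $z^{k\gamma\varepsilon'}p_j^{k(1-\gamma)/k_j}$ for which
$$k^{-1}\log|p|=(1-\gamma)u_j+\gamma u_0-G_j(r_1).$$
Its degree is at most $k$. Its nonzero coefficients are positive and occupy an interval of at least two integers. Taking $j$ large enough also ensures
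$$p(a)\le(1+a)^k\ \ (a>0),\qquad p(r_1)=(1+r_1)^k,\qquad|p|\le(e^{-R+C\gamma}N)^k,\tag{10}$$
where $C$ does not depend on $\gamma$.

*Step 2: powers.* Let $n=k\ell$ and $\varepsilon_1=r_1/(1+r_1)$, and write $p(z)^\ell=\sum_wm_0(w)\binom nwz^w$. By (9) and (10), $0\le m_0\le n+1$. The numbers
$$m_0(w)\binom nw\varepsilon_1^w(1-\varepsilon_1)^{n-w}$$
form the distribution of a sum of $\ell$ independent variables with generating function $p(r_1z)/p(r_1)$. These variables are bounded and have lattice span one. Their mean is $k\varepsilon_1$, because $p(a)/(1+a)^k$ is maximal at $r_1$.

Fix $T>1$. Apply the local central limit theorem to this sum and to the binomial distribution. It gives a positive continuous function $g_0$ such that
$$m_0(w)=g_0\big((w-n\varepsilon_1)/\sqrt n\big)+o(1)\quad\text{uniformly for }|w-n\varepsilon_1|\le(T+1)\sqrt n.\tag{11}$$

*Step 3: flattening.* Fix a small $\theta>0$. Let $\nu$ be the law of a sum of six independent uniform variables on $[-\theta/6,\theta/6]$. For integers $v$, put
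$$\kappa(v)=\frac1Z\int e^{iv\varphi}d\nu(\varphi)=\frac1Z\left(\frac{\sin(\theta v/6)}{\theta v/6}\right)^6,$$
where $Z\ge1$ is chosen so that $\sum_v\kappa(v)=1$. Let $\mathcal I$ be the set of integers within $T\sqrt n$ of $n\varepsilon_1$, and define
$$m_1(w)=m_0(w)\sum_{W\in\mathcal I}\frac{\kappa(w-W)}{m_0(W)}.$$

By (11), $1/m_0(W)=O(1)$ on $\mathcal I$. The terms with $|w-W|>n^{1/3}$ therefore contribute $O(n\cdot n^{-5/3})=o(1)$. In the remaining terms, $m_0(w)/m_0(W)=1+o(1)$ uniformly. Hence $0\le m_1\le1+o(1)$ everywhere, and $m_1=1+o(1)$ for $|w-n\varepsilon_1|\le(T-1)\sqrt n$.

The corresponding polynomial is
$$\sum_wm_1(w)\binom nwz^w=\sum_{W\in\mathcal I}\frac1{Zm_0(W)}\int e^{-iW\varphi}p(e^{i\varphi}z)^\ell\,d\nu(\varphi).$$
Since $N$ is Lipschitz and $N\ge c(1+|z|)$, we have $N(e^{i\varphi}z)\le e^{C\theta}N(z)$ for $|\varphi|\le\theta$. By (10), the modulus of this polynomial is at most $O(\sqrt n)\,(e^{-R+C\gamma+C\theta}N)^n$.

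Apply Lemma 7.3 to $m_1/\max(1,\max m_1)$. At any nonnegative rate below $R-C\gamma-C\theta$, the resulting operator is feasible in (4) for large $n$. By Chebyshev's inequality, its fidelity at noise $\varepsilon_1$ is at least $1-(T-1)^{-2}-o(1)$. Since $T$ is arbitrary, the optimal fidelity at that rate tends to one.

Block lengths not divisible by $k$ are handled by discarding copies. The noise can be raised from $\varepsilon$ to $\varepsilon_1$ by LOCC, by independently replacing copies with the separable state $\tau_1$. Letting $\gamma,\theta\to0$ proves the lemma. $\square$

By Lemma 7.1 and (6), $V_{R^*}$ satisfies the hypotheses of Lemma 7.4 with $R=R^*$. Together with (7), this proves the theorem. $\square$

### 7.3 Proof of Theorem 4.1

Both bounds use the same harmonic function. Let $\omega=x+iy=te^{i\theta}$ with $0<t\le1$ and $0\le\theta\le\pi/2$. Put $L=L(t)=10+\log(1/t)$, $\psi=\pi/2-\theta$, and
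$$H(\omega)=\operatorname{Im}\frac{\omega^2}{10+\log(i/\omega)}=t^2\,\frac{L\sin2\theta-\psi\cos2\theta}{L^2+\psi^2}.$$

**Lemma 7.5.** *The function $H$ has the following properties.*

*(a) $|H|\le2t^2/L$. On $\theta=0$, $H<0$. On $\theta=\pi/2$, $H=0$ and $\partial_xH\ge2y/L$.*

*(b) $H\ge tx/(2L^2)$ for $2/L\le\theta\le\pi/2$.*

*(c) $H\le C\min(x,y^2)$.*

*Proof.* Part (a) follows from the formula and from $\partial_xH(iy)=y(2/L+1/L^2)$.

For (b), the numerator $L\sin2\theta-\psi\cos2\theta$ is at least $8/\pi-\pi/2>0.9$ when $2/L\le\theta\le\pi/4$. It is at least $\cos\theta$ when $\theta\ge\pi/4$. Also $L^2+\psi^2\le1.03L^2$.

For (c), the numerator is at most $(2L+\pi/2)\cos\theta$, which gives $H\le Cx$. For $\theta\le\pi/8$ it is at most $2L\theta-1/2\le2L^2\theta^2$, which gives $H\le Cy^2$. For $\theta\ge\pi/8$ this bound follows from (a). $\square$

**Lemma 7.6.** *Under Conditions 1 and 3, the number*
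$$\delta=\log d-h(\varepsilon)-\varepsilon\log s-R^*$$
*is positive. For fixed $\tau_0,\tau_1$ and small $\varepsilon$, it is at least $c\,\varepsilon^3\log^2(1/\varepsilon)$.*

*Proof. Step 1: a nonnegative superharmonic function.* Let $v=V_{R^*}+R^*-\log d$. Then $v\in\mathcal P$,
$$v(z)\le\log\frac{\min\{N(z),N(|z|)\}}d,\qquad v(r)=\varepsilon\log(r/s)-\delta.\tag{12}$$
As a function of $\log a$, $v(a)$ is convex. It touches a translate of $\log(1+a)$ from below at $r$, so its derivative there is $\varepsilon$. Thus $v(a)\ge\varepsilon\log(a/s)-\delta$ for all $a>0$. Since $v(s)\le0$, it follows that $\delta\ge0$.

The inequality $v(a)\le\varepsilon\log(a/s)$ now holds at $a=r$ and $a=s$, and by convexity on $[r,s]$. Consequently, the function
$$g(z)=\varepsilon\log(|z|/s)-v(z)$$
is superharmonic on $\mathbb C\setminus\{0\}$, nonnegative on $r\le|z|\le s$, and at most $\delta$ on the positive axis.

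*Step 2: the corners.* Use the coordinate $z=-se^\omega$. The function $N$ is constant on an interval around $-s$, so none of its nonzero terms $|\alpha_i+\beta_iz|$ vanishes at $-s$. Hence $\log(N/d)$ is smooth near $\omega=0$, even in $y$, and zero on $y=0$. By (12), there are $t_0\in(0,1)$ and $C$, depending only on $N$, such that
$$v\le C\min(y^2,x^+)\qquad\text{for }|\omega|\le t_0.$$

Consider the domain $0<t<t_0$, $2/L(t)<\theta<\pi/2$. By Lemma 7.5(b), $v\le AH$ on its boundary for a large constant $A$, where $H(0)=0$. Here the bound $v\le Cy^2$ is used on $\theta=2/L$, and the bound $v\le Cx$ on the remaining boundary. By the maximum principle, $v\le AH$ in the domain. For $0\le\theta\le2/L$, we have directly $v\le4Ct^2/L^2$. By symmetry and Lemma 7.5(a),
$$v\le C_1t^2/L(t)\qquad\text{for }|\omega|=t\le t_0,$$
where $C_1$ depends only on $N$.

*Step 3: propagation to the positive axis.* Choose $t>0$ such that
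$$t\le\min\{t_0,\log(s/r)\},\qquad t/L(t)\le\varepsilon/(6\pi C_1).\tag{13}$$
On the circle $|\omega|=t$, Steps 1 and 2 give $g\ge\varepsilon x^+-C_1t^2/L(t)$. The mean of $x^+$ on this circle is $t/\pi$. The Poisson kernel is at least $1/3$ when $|\omega|\le t/2$. Since $g$ is superharmonic,
$$g\ge\frac{\varepsilon t}{3\pi}-\frac{C_1t^2}{L(t)}\ge\frac{\varepsilon t}{6\pi}\qquad\text{for }|\omega|\le t/2.$$

In particular, this bound holds on an arc $J$ of $|z|=s$ with angular length $t$. Put $r'=\max(r,s/2)$ and $a=(r'+s)/2$. Let $\mathrm{hm}(J)>0$ be the harmonic measure of $J$, seen from $a$, in the annulus $r'<|z|<s$. The minimum principle gives
$$\delta\ge g(a)\ge\frac{\varepsilon t}{6\pi}\,\mathrm{hm}(J)>0.$$
For small $\varepsilon$, the annulus and the point $a$ are fixed, so $\mathrm{hm}(J)\ge ct$. Moreover, (13) allows $t=c\,\varepsilon\log(1/\varepsilon)$. This proves the lemma. $\square$

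With $s=d-1$, Lemma 7.6 and (7) prove the strict inequality and the lower bound in the theorem. The upper bound is obtained by constructing a function to which Lemma 7.4 applies.

*Step 1: coordinates.* From now on let $s=d-1$ and $\omega=x+iy=(z+s)/(z-s)$. The region $|z|>s$ corresponds to $x>0$. The points $z=0$ and $z=\infty$ correspond to $\omega=-1$ and $\omega=1$. Define
$$\Lambda(\omega)=\log\frac{|z|}s=\operatorname{artanh}\frac{2x}{1+|\omega|^2},\qquad B=\log\frac{\min\{N(z),N(|z|)\}}d .$$
By (8), $B=0$ for $x\le0$, and
$$\frac{N(z)}d=\frac{|\omega-1/d|+1-1/d}{|\omega-1|}.$$
For $x\ge0$, three estimates hold:
$$\log\frac{N(|z|)}d\ge\frac\Lambda2,\qquad\log\frac{N(z)}d\ge cy^2\ \ (|\omega|\le0.9),\qquad\log\frac{N(z)}d\ge c\Lambda\ \ (|\omega|^2\ge\tfrac12).\tag{14}$$

The first is the arithmetic-geometric mean inequality applied to $N(|z|)/d=(1+(d-1)e^\Lambda)/d$. The second follows from Heron's formula for the triangle with vertices $\omega,1/d,1$, whose area is $(1-1/d)|y|/2$. For the third, $\log(N/d)$ is positive and continuous on the region away from $\omega=1$, and its ratio to $\Lambda$ tends to one at $\omega=1$. For large $|\omega|$ it is at least $c/|\omega|$, while $\Lambda\le C/|\omega|$. Compactness gives the estimate.

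*Step 2: a function on the right half-plane.* Put $Y(\omega)=\Lambda(\omega)-\Lambda(2\omega)$. On $\{x>0\}\setminus\{1\}$ this function is subharmonic, is at most $\Lambda$, and has the sign of $|\omega|^2-1/2$. It vanishes on $x=0$, where
$$\partial_xY=\frac{4y^2-2}{(1+y^2)(1+4y^2)}.$$
Also $Y\ge cx$ for $0.8\le|\omega|\le0.9$ and $x\ge0$.

Extend $H^+=\max(H,0)$ evenly in $y$. By Lemma 7.5(a), it vanishes near the positive real axis, so it is subharmonic on the right half of the unit disc. By Lemma 7.5(c), there is a constant $C_2$ such that $C_2Y\ge H^+$ for $0.8\le|\omega|\le0.9$. For $x\ge0$, define
$$v_0=\begin{cases}\eta\max(H^+,C_2Y),&|\omega|\le0.9,\\ \eta C_2Y,&|\omega|\ge0.8.\end{cases}$$
This function is nonnegative, vanishes on $x=0$, and is subharmonic on $\{x>0\}\setminus\{1\}$. Note that $x\le\Lambda$ on the right half of the unit disc. By (14) and Lemma 7.5(c), we can therefore fix $\eta>0$, depending only on $d$, such that $v_0\le B$.

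*Step 3: gluing.* Put $b=9\eta^{-1}\varepsilon\log(1/\varepsilon)$, with $\varepsilon$ small enough that $b\le1$. Define
$$\phi=-3\varepsilon b^2\operatorname{Re}\frac1{b+|x|+iy},\qquad v=\begin{cases}v_0+\phi,&x\ge0,\\ \varepsilon\Lambda+\phi,&x\le0.\end{cases}$$
The function $\phi$ is negative and is harmonic off $x=0$. Thus $v\le B$.

To verify the submean inequality at a point $iy$, replace $v_0$ nearby by one of its smooth minorants $0$, $\eta H$ or $\eta C_2Y$. Let $D(y)$ be the $x$-derivative of that minorant at $iy$. The resulting function agrees with $v$ on $x=0$, and the jump of its $x$-derivative is
$$\mathcal J=D(y)-\frac{2\varepsilon}{1+y^2}+6\varepsilon b^2\frac{b^2-y^2}{(b^2+y^2)^2}.$$
Its mean on a small circle of radius $t$ is $v(iy)+\mathcal Jt/\pi+O(t^2)$. It therefore suffices to show that $\mathcal J>0$. Since $b\le1$, the last two terms of $\mathcal J$ always sum to at least $-8\varepsilon/(1+y^2)$.

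- For $|y|\le b/2$, use the minorant $0$. Then $\mathcal J\ge-2\varepsilon+2.88\varepsilon>0$.
- For $b/2<|y|\le0.85$, use $\eta H$. Then $D(y)\ge\eta b/L(b/2)\ge9\varepsilon$ for small $\varepsilon$.
- For $|y|>0.85$, use $\eta C_2Y$. Then $D(y)\ge c/(1+y^2)$, which exceeds $8\varepsilon/(1+y^2)$ for small $\varepsilon$.

The point $z=s$ is a removable singularity, since $v\to0$ there. Hence $v$ is a subharmonic function of $z\in\mathbb C$.

*Step 4: conclusion.* The function $v-\varepsilon\Lambda$ equals $\phi$ on $|z|\le s$, so it too is subharmonic on $\mathbb C$. It is a minorant of $B-\varepsilon\Lambda^+$, and its value at $z=0$ is at least $-3\varepsilon b^2$.

Let $\tilde v$ be the largest subharmonic minorant of $B-\varepsilon\Lambda^+$. By Lemma 7.1, $\tilde v\in\mathcal P$, and so $\tilde v(r)\ge\tilde v(0)\ge-3\varepsilon b^2$. Set
$$u(z)=h(\varepsilon)+\varepsilon\log|z|+\tilde v(z)-\tilde v(r).$$
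Then $u\in\mathcal P$ and $u(r)=\log(1+r)$. For $a\le r$ we have $u(a)\le h(\varepsilon)+\varepsilon\log a\le\log(1+a)$. Finally, $\varepsilon\Lambda+\tilde v\le\log(N/d)$ gives
$$u\le\log N-E+3\varepsilon b^2.$$
Lemma 7.4 yields $D_\Gamma(\rho)\ge E-3\varepsilon b^2$, which is the required bound. $\square$

### 7.4 Proof of Theorem 5.1

The partial transpose of $\sum_{i=0}^3y_i\Phi_i$ is Bell diagonal, with eigenvalues $\frac12\sum_jy_j-y_i$ for $i=0,\dots,3$. Thus $\tau_0=\Phi_0$ and $\tau_1=\sum_{i\ge1}q_i\Phi_i$ satisfy Condition 1, with
$$N(z)=\tfrac12|1-z|+\tfrac12\sum_{i=1}^3|1+(1-2q_i)z|.$$
On $[-1/(1-2q_3),1]$, every expression inside the moduli is nonnegative and $N=2$. If $q_3>0$, Condition 3 holds with $d=2$ and $s=1$. Lemma 7.6 and (7) give the strict inequality, and Section 1.1 transfers it to the channel.

Suppose that $q_3=0$. The upper bound $D_\Gamma(\rho)\le\log2-h(\varepsilon)$ is due to Rains [9]. For the lower bound, define operators $M_w$ by
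$$\big(\Phi_0+r\Phi_3+\xi(\Phi_1+\Phi_2)\big)^{\otimes n}=\sum_w\xi^wM_w,$$
and let $M$ be the sum of the $M_w$ with $|w-n\varepsilon|\le n^{2/3}$. Its nonzero eigenvalues are nonnegative powers of $r<1$, so $0\le M\le I$. Also $\operatorname{tr}M\rho^{\otimes n}$ is the probability that a binomial$(n,\varepsilon)$ variable lies in this window, which tends to one.

The partial transpose of one tensor factor has eigenvalues $\xi\pm(1-r)/2$ and $(1+r)/2$, the last with multiplicity two. For $|\xi|=r$, all of these have modulus at most $(1+r)/2$. Cauchy's estimate gives $\|M_w^\Gamma\|_\infty\le((1+r)/2)^nr^{-w}$. Hence
$$\|M^\Gamma\|_\infty\le e^{-n(\log2-h(\varepsilon))+o(n)},$$
and (4) shows that every rate below $\log2-h(\varepsilon)$ is achievable. $\square$
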